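\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\emp}{\langle\,\rangle}
\newcommand{\sz}[1]{\lVert #1\rVert}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\cl}{\mathsf{l}}
\newcommand{\crr}{\mathsf{r}}
\newcommand{\cb}{\mathsf{b}}
\newcommand{\Calls}{\mathcal{C}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\fun}{fun}
\DeclareMathOperator{\body}{body}
\DeclareMathOperator{\opn}{open}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\tin}{in}
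\DeclareMathOperator{\tout}{out}

\title{From Levels to Positions: a Polynomial Bound on the Bookkeeping of Optimal $\lambda$-Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\small\noindent{\sc Abstract:}
Lamping's algorithm shares $\beta$-steps optimally, at the price of duplication and bookkeeping steps. Polynomial bounds on its total overhead were known for typed fragments in which no bookkeeping is needed. We prove such a bound for all untyped terms. If call-by-need, call-by-name or call-by-value evaluates a closed term of size $m$ in $n\geq 1$ $\beta$-steps, then lazy reduction of its sharing graph takes $O(m^2n^4)$ interactions, brackets and croissants included. If leftmost reduction reaches the normal form $u$ in $n$ steps, then full normalization takes $O(m^2(n+|u|)^4)$ interactions. The proof replaces the level of a node by a position, as Martini, Masini and Zorzi do for modal natural deduction.
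\end{quotation}

\section{Introduction}

Optimal reduction has been understood semantically for a long time, while its cost has remained hard to assess. L\'evy~\cite{Levy} defined which redexes of a $\lambda$-term ought to be contracted together, and Lamping~\cite{Lamping} found a graph rewriting algorithm that does so in a single step. Between two such steps the algorithm duplicates nodes, by means of \emph{fans}, and updates their levels, by means of \emph{brackets} and \emph{croissants}. The second activity is called bookkeeping, and it often dominates the computation.

This raises a basic question: \emph{when all of its steps are counted, is the optimal algorithm at most polynomially slower than an ordinary evaluator?} The issue goes back to Lawall and Mairson~\cite{LM96}; see~\cite{Asperti17,GS17} for later discussions. To our knowledge it has remained open for the untyped calculus. We answer it positively for call-by-name, call-by-value, call-by-need and leftmost normalization. The algorithm is the standard one of Asperti and Guerrini's book~\cite{AG98}, with no optimization rule added.

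\subsubsection*{The idea in a nutshell}
Martini, Masini and Zorzi~\cite{MMZ} observed that a numerical level carries too little information to follow the reduction of modal proofs. They replace it by a \emph{position}, a sequence of tokens. Introducing a modality binds the last token, eliminating it instantiates that token, and reduction replaces one prefix by another.

The levels of a sharing graph have a similar defect. Brackets raise them and croissants lower them, so a level says nothing about the work that remains. We refine levels into positions, with the following effects:
\begin{itemize}
\item[--] an argument binds a token and each use of the argument instantiates it, so one annotation serves all the uses of a shared value;
\item[--] fans, brackets and croissants become elementary prefix replacements, and each of them makes a position smaller;
\item[--] the size of positions grows only linearly during a call-by-need evaluation.
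\end{itemize}
Hence no node can be crossed many times, and a polynomial bound follows.

\subsubsection*{A short history}
Gonthier, Abadi and L\'evy~\cite{GAL} explained Lamping's algorithm through a context semantics related to the geometry of interaction. The first results on cost were negative. Lawall and Mairson~\cite{LM96} gave terms that can be normalized in linear time but cause exponential bookkeeping. Asperti and Mairson~\cite{AM01} proved that the total cost is not elementary in the number of shared $\beta$-steps.

Positive results have left the bookkeeping aside. Lawall and Mairson~\cite{LM97} related the number of fan interactions to the number of L\'evy labels. Baillot, Coppola and Dal Lago~\cite{BCD} showed that sharing graphs respect the complexity bounds of light and elementary affine logic. The closest result to ours is by Guerrini and Solieri~\cite{GS17}: for elementary and light linear logic, the overhead with respect to proof-net reduction is quadratic. In these logics levels never change, and brackets and croissants are absent.

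\subsubsection*{Content of the paper}
Section~\ref{sec:pos} introduces positions and Section~\ref{sec:graphs} recalls the algorithm. In Section~\ref{sec:eval} we annotate an ordinary evaluator with positions and bound their size. Section~\ref{sec:nets} turns an evaluation into a net and bounds the length of its reductions. Section~\ref{sec:cons} transfers the bound to sharing graphs (Theorem~\ref{thm:main}). We close by comparing the proof with earlier techniques.

\subsubsection*{On the cost measure}
By~\cite{LM96,AM01}, no polynomial bound can hold in terms of an arbitrary normalizing reduction, or in terms of the algorithm's own $\beta$-steps. Bookkeeping accumulates on terms such as $\underline 2(\underline 2(\cdots(\underline 2\,I)))$, with $\underline 2$ a Church numeral. These have short reductions only if one reduces under an abstraction before copying it, which the usual evaluators never do.

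The number of leftmost steps is a natural measure, since it is polynomially related to time on Turing machines~\cite{ADL16}. We use the number of call-by-need steps, which is never larger and can be exponentially smaller. The bound for leftmost steps is then a special case.

\section{Preliminary Notions}\label{sec:pos}

Fix an infinite set of \emph{tokens}, ranged over by $\xi$. \emph{Entries} are built from tokens with four \emph{constructors}:
\[
s ::= \xi \mid \cc \mid \cl(s) \mid \crr(s) \mid \cb(s,s).
\]
A \emph{position} is a finite sequence of entries. We write $\emp$ for the empty position, use juxtaposition for concatenation, and let $\len\alpha$ be the number of entries of $\alpha$. The \emph{size} $\sz\alpha$ is the number of occurrences of constructors in $\alpha$.

A \emph{substitution} $\sigma$ maps tokens to entries, and $\sigma(\alpha)$ is called an \emph{instance} of $\alpha$. If no token occurs twice in $\alpha$, then
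\begin{equation}\label{eq:size}
\sz{\sigma(\alpha)}=\sz\alpha+\sum_{\xi\text{ in }\alpha}\sz{\sigma(\xi)}.
\end{equation}

\begin{definition}[Unfolding]
For a constructor $f$ of arity $a$ and a number $i\ge 0$, the partial map $\partial_{f,i}$ is the prefix replacement
\[
\partial_{f,i}\bigl(\alpha\, f(s_1,\dots,s_a)\,\gamma\bigr)=\alpha\, s_1\cdots s_a\,\gamma
\qquad(\len\alpha=i).
\]
It is undefined on all other positions.
\end{definition}

The following properties are immediate.

\begin{lemma}\label{lem:unfold}
The map $\partial_{f,i}$ is injective, lowers the size by one, and preserves the tokens. Suppose that $\partial_{f,i}\alpha$ is defined and that $f$ has arity $a$.
\begin{enumerate}
\item $\partial_{f,i}(\sigma(\alpha)\gamma)=\sigma(\partial_{f,i}\alpha)\gamma$ for all $\sigma$ and $\gamma$.
\item If $\partial_{g,i}\alpha$ is defined, then $g=f$.
\item If $\partial_{g,j}\alpha$ is defined and $i<j$, then
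$\partial_{f,i}\partial_{g,j}\alpha=\partial_{g,j+a-1}\partial_{f,i}\alpha$, both sides being defined.
\end{enumerate}
\end{lemma}

\section{Terms and Sharing Graphs}\label{sec:graphs}

The size $|M|$ of a term is the number of nodes of its syntax tree. Throughout, $t$ is a closed $\lambda$-term with pairwise distinct bound variables, and $m=|t|$. Subterms of $t$ are always taken as \emph{occurrences}. The \emph{level} of a subterm $M$ is the number of arguments of applications in which $M$ lies, counting $M$ itself if it is an argument.

\subsection{Graphs and interactions}
A \emph{sharing graph} has finitely many nodes. Each has a natural number as its \emph{index}, one \emph{principal} port, and the \emph{auxiliary} ports listed below. The graph has one further port, the \emph{root}. The ports are paired off by \emph{wires}.

\begin{center}
\begin{tabular}{|l|l|c|}
\hline
\textbf{node} & \textbf{auxiliary ports} & \textbf{offset}\\ \hline
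abstraction $\lambda$ & body, variable & \\
application $@$ & result, argument & \\ \hline
fan & $\cl$, $\crr$ & $0$\\
bracket & $\cb$ & $+1$\\
croissant & $\cc$ & $-1$\\ \hline
plug & none & \\ \hline
\end{tabular}
\end{center}

Abstractions and applications are \emph{logical} nodes. Fans, brackets and croissants are \emph{control} nodes. The auxiliary ports of a control node are named by constructors, and its offset is their arity minus one.

The graph $[M]_k$ has a top wire and one wire for each free variable.
\begin{itemize}
\item $[x]_k$ is a croissant of index $k$. Its auxiliary port is on the top wire and its principal port is on the wire of $x$.
\item $[\lambda x.P]_k$ has a $\lambda$ of index $k$ with its principal port on the top wire. The body port is joined to the top of $[P]_k$. The variable port is joined to the wire of $x$, or to a plug if $x$ is not free in $P$.
\item $[MN]_k$ has an $@$ of index $k$ with its result port on the top wire. The principal port is joined to the top of $[M]_k$, and the argument port to the top of $[N]_{k+1}$. Each variable wire of $[N]_{k+1}$ passes through a bracket of index $k$. Then the two wires of each variable free in both $M$ and $N$ are merged by a fan of index $k$, the one from $M$ entering at $\cl$. The principal ports of these control nodes point toward the binder.
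\end{itemize}
The graph $[t]$ is $[t]_0$ with its top wire attached to the root.

Two nodes whose principal ports are joined form an \emph{active pair}. An \emph{interaction} contracts an active pair by one of two rules.
\begin{description}
\item[Annihilation.] The nodes have the same index, and are either control nodes of the same kind or a $\lambda$ and an $@$. They are removed, and the wires at corresponding auxiliary ports are connected. Body corresponds to result, and variable to argument. Closed loops of wire are discarded.
\item[Commutation.] A control node $v$ faces a logical or control node $w$ of greater index. For each auxiliary port $a$ of $v$ we make a copy $w_a$ of $w$, with the offset of $v$ added to its index, whose principal port takes the place of $a$. For each auxiliary port $b$ of $w$ we make a copy $v_b$ of $v$, whose principal port takes the place of $b$. Port $b$ of $w_a$ is joined to port $a$ of $v_b$, and $v,w$ are removed.
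\end{description}
No garbage collection is needed for our bounds.

\subsection{Lazy reduction}
A \emph{walk} carries a position along wires and through control nodes. Consider a control node of index $i$. A walk entering its principal port with $\alpha$ leaves with $\partial_{f,i}\alpha$, by the auxiliary port $f$ for which this is defined. A walk entering the auxiliary port $f$ with $\alpha$ leaves by the principal port with $\partial_{f,i}^{-1}\alpha$. This is the context semantics of~\cite{Lamping,GAL}, restricted to the levels in use.

\begin{lemma}\label{lem:var}
Consider a variable occurrence of level $k+d$ whose binder has level $k$. Its path to the binder in $[t]$ crosses at most $m$ control nodes. A walk along this path turns $\beta=\alpha s_1\cdots s_d$, where $\len\alpha=k$, into
\[
\widehat\beta=\alpha\; o(s_1,\dots,s_d).
\]
Here $o$ is an expression that depends only on the occurrence, uses each $s_i$ once, and has one constructor for each node crossed.
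\end{lemma}
\begin{proof}
The croissant appends $\cc$. Each fan applies $\cl$ or $\crr$ to the last entry, and each of the $d$ brackets merges the last two entries. Every application contributes at most two nodes to the path, and a term with $a$ applications has size at least $2a+1$.
\end{proof}

The occurrence to which $\widehat\beta$ refers will always be clear. The lazy strategy reads the graph in leftmost-outermost order and contracts the first active pair that it meets. It has a \emph{weak} mode and a \emph{full} mode.

\begin{definition}[Visit]
A \emph{visit} from a port, with a given position, walks along the wire of that port and through control nodes until one of the following happens.
\begin{enumerate}
\item It comes to a wire between two principal ports. The whole procedure halts and \emph{selects} that active pair.
\item It enters an $@$ by the result port with position $\alpha$. It then makes a visit from the principal port with $\alpha$, followed by a visit from the argument port with $\alpha\xi$, for a fresh token $\xi$.
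\item It enters a $\lambda$ by the principal port with position $\alpha$. In weak mode it returns. In full mode it makes a visit from the body port with $\alpha$.
\item It enters a $\lambda$ by the variable port. It returns.
\end{enumerate}
In any other situation the visit fails.
\end{definition}

A visit that returns \emph{traces} a syntax tree, with an application, an abstraction or a variable for each use of clause 2, 3 or 4. This is the usual read-back. The binder of each variable is recovered from the carried positions as in~\cite{GAL,AG98}, and plays no role in our count.

\begin{definition}[Lazy reduction]
Start from $[t]$. Make a visit from the root with position $\emp$, contract the selected pair, and repeat. The reduction \emph{ends} when the visit returns without selecting a pair.
\end{definition}

\section{Evaluation with Positions}\label{sec:eval}

\subsection{Calls}
A \emph{call} is a pair $J=(M,\rho)$, where $M$ is a subterm of $t$ and the environment $\rho$ gives a \emph{binding} to each variable whose binder encloses $M$. A binding is a call or a \emph{parameter} $z_K$, a variable named by a call $K$. We speak of variable, abstraction and application calls according to the form of $M$. For $A=(MN,\rho)$ put $\fun A=(M,\rho)$ and $\arg A=(N,\rho)$.

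The procedure $\val$ maps calls to calls.
\begin{itemize}
\item If $J$ is an abstraction, or a variable bound to a parameter, then $\val J=J$.
\item If $J=(x,\rho)$ and $\rho(x)$ is a call, put $\nxt J=\rho(x)$ and return $\val(\nxt J)$.
\item If $J$ is an application, compute $\val(\fun J)$. If this is an abstraction $(\lambda x.P,\rho')$, we say that $J$ is a \emph{$\beta$-call}, put
\[
\nxt J=\body J=(P,\rho'[x\mapsto\arg J]),
\]
and return $\val(\nxt J)$. Otherwise $J$ is \emph{neutral} and $\val J=J$.
\end{itemize}
The procedure $\nf$ maps calls to terms. It first computes $V=\val J$.
\begin{itemize}
\item If $V=(x,\rho)$, then $\nf J=\rho(x)$.
\item If $V$ is neutral, then $\nf J=\nf(\fun V)\,\nf(\arg V)$.
\item If $V=(\lambda x.P,\rho)$, put $\opn J=(P,\rho[x\mapsto z_J])$. Then $\nf J=\lambda z_J.\nf(\opn J)$.
\end{itemize}
Let $R=(t,\emptyset)$. The \emph{weak run} computes $\val R$ and the \emph{full run} computes $\nf R$.

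These are the recursive forms of Krivine's machine and of its strong variant. We use their known correctness~\cite{Cregut,GN19}. The weak run terminates exactly when $t$ has a weak head normal form, and the full run terminates exactly when $t$ has a normal form, which it returns. The clause for $\beta$-calls is executed once for each weak head step in the first case, and once for each leftmost step in the second.

From now on we fix a mode and assume that its run terminates. In full mode, $u$ denotes the normal form.

\begin{definition}[Lazy cost]
Let $\Calls$ be the set of calls on which $\val$ is invoked during the run, and let $D=|\Calls|$. The \emph{lazy cost} $n$ is the number of distinct $\beta$-calls in $\Calls$.
\end{definition}

\begin{remark}\label{rem:cost}
The number $n$ is at most the number of weak head steps in weak mode, and of leftmost steps in full mode. A call-by-need evaluator stores $\val(\arg A)$ when it is first computed. It omits only repeated invocations, so it still processes every call in $\Calls$. A call-by-value evaluator computes and stores $\val(\arg A)$ before entering $\body A$. If it terminates, it too processes every call of the weak run. Thus both perform at least $n$ $\beta$-steps.
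\end{remark}

Every call in $\Calls$ other than $R$ has the form $\fun A$, $\arg A$, $\body A$ or $\opn K$, for a call $A$ or $K$ invoked earlier, its \emph{parent}. The parent is unique: the occurrence tells whether the call is a function, an argument or a body, and for a body the last binding identifies $A$ or $K$. So $\Calls$ is a tree with root $R$.

\begin{lemma}\label{lem:count}
In weak mode there are no neutral calls, and $D\le 3n+1$. In full mode $\nf$ is invoked on $\fun A$ and $\arg A$ for every neutral $A\in\Calls$, and $D\le 3n+|u|$.
\end{lemma}
\begin{proof}
A weak run creates no parameters, so all its results are abstractions. Every call other than $R$ is then one of the at most three children of a $\beta$-call.

In a full run, we claim that every result of $\val$ that is not an abstraction occurs as the call $V$ in some invocation of $\nf$. Argue by induction on the nesting of invocations. The claim is clear for an invocation made by $\nf$. An invocation on $\nxt J$ has the same result as the one on $J$. If $\val(\fun A)$ is not an abstraction, then $\val A=A$. By induction $\nf$ meets $A$, and it is then invoked on $\fun A$.

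Hence the number $a$ of neutral calls is at most the number of applications in $u$. The number $l$ of calls $\opn K$ is at most the number of abstractions in $u$. Counting children gives $D\le 1+3n+2a+l\le 3n+|u|$.
\end{proof}

The \emph{enclosing call} of a call other than $R$ is given by
\[
\enc(\fun A)=\enc(\arg A)=A,\quad
\enc(\body A)=\val(\fun A),\quad
\enc(\opn K)=\val K.
\]
In each case $\enc$ moves to the immediately enclosing subterm and restricts the environment. So iterating $\enc$ from a variable call leads to the body of its binder. That call is $\body A$ if the variable is bound to $\arg A$, and $\opn K$ if it is bound to $z_K$.

\subsection{The positions of a call}
We give each $J\in\Calls$ two positions: $p_J$ for its subterm and $q_J$ for its value. The first is defined when $\val J$ is invoked, the second when it returns. Take a distinct token $\xi_A$ for each application call $A$, and put
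\[
p_R=\emp,\quad p_{\fun A}=p_A,\quad p_{\arg A}=p_A\,\xi_A,\quad
p_{\body A}=q_{\fun A},\quad p_{\opn K}=q_K,
\]
\[
q_J=
\begin{cases}
p_J & \text{if }\val J=J,\\
q_{\body J} & \text{if $J$ is a $\beta$-call},\\
\theta_J(q_{\arg A}) & \text{if $J$ is a variable bound to }\arg A.
\end{cases}
\]
In the last case $\theta_J$ is a substitution such that
\begin{equation}\label{eq:theta}
\theta_J(q_{\fun A}\,\xi_A)=\widehat{p_J}.
\end{equation}
The clause for $p_{\arg A}$ corresponds to the rule $\Box I$ of~\cite{MMZ}. The clause for variables corresponds to the instantiation made when $\Box I$ is followed by $\Box E$.

For example, let $t=(\lambda x.xx)(\lambda y.y)$ and $B=\body R$. The argument $\lambda y.y$ has $p=q=\xi_R$. The two occurrences of $x$ have $q=\cl(\cc)$ and $q=\crr(\cb(\xi_B,\cc))$. The call on $y$ instantiates $\xi_B$ with $\cc$, so $q_R=\crr(\cb(\cc,\cc))$. These four constructors are the four control nodes that $\lambda y$ crosses on its way to the root.

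\begin{lemma}\label{lem:pos}
The substitutions $\theta_J$ exist, and the following hold for $J\in\Calls$.
\begin{enumerate}
\item The length of $p_J$ is the level of the subterm of $J$.
\item The tokens of $p_J$ and those of $q_J$ are the $\xi_A$ such that $\arg A$ is $J$ or an ancestor of $J$. Each occurs exactly once in $p_J$ and in $q_J$.
\item If $K$ is obtained from $J$ by iterating $\enc$, then a prefix of $p_J$ is an instance of $p_K$.
\item The position $q_J$ is an instance of $p_{\val J}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction along the run. It suffices to prove (3) for $K=\enc J$. For functions and arguments, the claims about $p_J$ follow directly from those about the parent. For $\body A$ and $\opn K$ they follow from (2) and (4) for $\fun A$ and $K$, since an abstraction and its body have the same level.

The claims about $q_J$ need an argument only when $J$ is a variable bound to $\arg A$. By (3), applied to $\body A$, we have $p_J=\theta(q_{\fun A})s_1\cdots s_d$ for some $\theta$. By (2), $\xi_A$ does not occur in $q_{\fun A}$. We obtain $\theta_J$ from $\theta$ by mapping $\xi_A$ to the entry $o(s_1,\dots,s_d)$ of Lemma~\ref{lem:var}.

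The positions $q_{\arg A}$ and $q_{\fun A}\xi_A$ have the same tokens, once each. Applying $\theta_J$ shows that $q_J$ has the same tokens as $\widehat{p_J}$, hence as $p_J$, with the same multiplicities. This gives (2). Claim (4) is inherited from $\arg A$, because $\val J=\val(\arg A)$.
\end{proof}

\subsection{Positions are small}
A variable call substitutes parts of one position into another, so sizes might be expected to double at each step. The next proposition excludes this.

\begin{proposition}[size of positions]\label{prop:small}
For all $J\in\Calls$ we have $\sz{p_J}\le m(D-1)$ and $\sz{q_J}\le mD$.
\end{proposition}
\begin{proof}
List the tree $\Calls$ in preorder, taking the children of a call in the order $\fun$, $\arg$, $\body$, $\opn$. An argument thus precedes the body, although the run may evaluate it much later. Let $\tin J$ be the number of calls listed before $J$. Let $\tout J$ be $\tin J$ plus the number of calls in the subtree of $J$, leaving out the subtree of $\opn J$. Put
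\[
a(J)=m\cdot\tin J-\sz{p_J},\qquad b(J)=m\cdot\tout J-\sz{q_J}.
\]
We prove by induction along the run that
\[
a(J)\ge a(\enc J)\quad(J\ne R),\qquad\qquad b(J)\ge a(\val J).
\]

If $J$ is $\fun A$ or $\arg A$, then $\sz{p_J}=\sz{p_A}$ and $\tin J\ge\tin A$, so $a(J)\ge a(A)$. If $J=\body A$, then $p_J=q_{\fun A}$ and $\tin J\ge\tout(\fun A)$. Hence
\[
a(J)\ge b(\fun A)\ge a(\val(\fun A))=a(\enc J).
\]
The case $J=\opn K$ is the same, with $K$ in place of $\fun A$.

The second inequality is clear if $\val J=J$. If $J$ is a $\beta$-call, then $\tout J\ge\tout(\body J)$, so $b(J)\ge b(\body J)\ge a(\val J)$.

Finally let $J$ be a variable bound to $\arg A$, and let $B=\body A$. By \eqref{eq:size} and Lemma~\ref{lem:pos}(2), $\theta_J$ increases the sizes of $q_{\arg A}$ and of $q_{\fun A}\xi_A=p_B\xi_A$ by the same amount. By \eqref{eq:theta} and Lemma~\ref{lem:var},
\[
\sz{q_J}-\sz{q_{\arg A}}=\sz{\widehat{p_J}}-\sz{p_B}\le m+\sz{p_J}-\sz{p_B}.
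\]
We have $\tout J=\tin J+1$ and $\tin B\ge\tout(\arg A)$. Also $a(J)\ge a(B)$, because $B$ is reached from $J$ by iterating $\enc$. Therefore
\begin{align*}
b(J)&\ge a(J)+\sz{p_B}-\sz{q_{\arg A}}\\
&\ge a(B)+\sz{p_B}-\sz{q_{\arg A}}
= m\cdot\tin B-\sz{q_{\arg A}}\\
&\ge b(\arg A)\ge a(\val J).
\end{align*}

Since $a(R)=0$, all the numbers $a(J)$ and $b(J)$ are nonnegative. It remains to note that $\tin J\le D-1$ and $\tout J\le D$.
\end{proof}

\section{Position nets and normalization}\label{sec:nets}

A wire of a sharing graph may be used with many positions. We now separate these uses.

\begin{definition}[Position net]
A \emph{position net} is a graph as in Section~\ref{sec:graphs}, without plugs and with two changes. A control node has a single auxiliary port, named by a constructor $f$; with index $i$, we call it an $(f,i)$-node. A logical node may have any finite number of auxiliary ports of each of its two sorts.

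Every wire has a label $H^\alpha$, where $H$ is a \emph{name} and $\alpha$ a position. The labels satisfy the following conditions.
\begin{description}
\item[N1.] If the principal wire of an $(f,i)$-node has label $H^\alpha$, then $\partial_{f,i}\alpha$ is defined and the auxiliary wire has label $H^{\partial_{f,i}\alpha}$.
\item[N2.] If the principal wire of a logical node has label $H^\alpha$, its index is $\len\alpha$. Each auxiliary port carries a triple $(K,\sigma,\gamma)$, and its wire has label $K^{\sigma(\alpha)\gamma}$.
\item[N3.] For each name, at most one $\lambda$ and at most one $@$ have that name on their principal wire. If both exist they are \emph{partners}, and a bijection is given between their auxiliary ports. It matches body with result and variable with argument, and it preserves triples.
\end{description}
\end{definition}

\subsection{Contractions}
Two $(f,i)$-nodes annihilate. Partners annihilate along their bijection. An $(f,i)$-node commutes with a node of greater index as in Section~\ref{sec:graphs}, with offset the arity of $f$ minus one. A commutation leaves exactly one copy of the node of greater index. We identify this copy with the original; a logical node keeps its triples and its partner.

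\begin{definition}[Rank]
Suppose that all positions on the wires of a net have size at most $S$. Consider a node whose principal wire has position $\alpha$. Its \emph{weight} is $\sz\alpha$ if it is a control node, and $1+kS\sz\alpha$ if it is a logical node with $k$ auxiliary ports. The \emph{rank} of the net, relative to $S$, is the sum of the weights.
\end{definition}

By N1, every weight is at least $1$.

\begin{theorem}[normalization]\label{thm:norm}
Every active pair of a position net can be contracted. The result is a position net with the same size bound $S$ and a smaller rank. Hence no reduction sequence is longer than the rank.
\end{theorem}
\begin{proof}
Let $H^\alpha$ label the wire of the pair. Old wires keep their labels in all cases, so nodes outside the pair keep their weights.

\emph{Two logical nodes.} By N3 they are partners. By N2, wires at corresponding ports have equal labels and can be connected. Two positive weights disappear.

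\emph{Two control nodes of equal index.} By Lemma~\ref{lem:unfold}(2) they have the same constructor. Their auxiliary wires have equal labels, and again two positive weights disappear.

\emph{An $(f,i)$-node and a $(g,j)$-node with $i<j$.} They commute. Give the new wire the name $H$ and the position $\partial_{f,i}\partial_{g,j}\alpha$. Lemma~\ref{lem:unfold}(3) gives N1 for both new nodes. Both weights fall from $\sz\alpha$ to $\sz\alpha-1$.

\emph{An $(f,i)$-node and a logical node with $k$ auxiliary ports.} Since $\alpha'=\partial_{f,i}\alpha$ is defined, $i<\len\alpha$, so the nodes commute. The logical node now has position $\alpha'$ on its principal wire, and its new index is $\len\alpha'$. At a port with triple $(K,\sigma,\gamma)$, give the new wire the label $K^{\sigma(\alpha')\gamma}$. Then N2 holds, and Lemma~\ref{lem:unfold}(1) gives N1 for the $k$ new control nodes. These weigh at most $kS$ together. The logical node loses weight $kS$, and the old control node disappears.

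Each new position is an unfolding of an old one, so the bound $S$ is kept. Condition N3 is unaffected.
\end{proof}

\subsection{The net of a run}
The \emph{outer heads} are $R$, the calls $\opn K$, and the calls $\fun A$ and $\arg A$ for neutral $A$. In full mode these are exactly the calls on which $\nf$ is invoked, by Lemma~\ref{lem:count}. A \emph{head} is an outer head or a call $\fun A$ with $A$ a $\beta$-call. Heads will be the names of our net.

The \emph{chain} of a head $H$ is the sequence
\[
H=J_0,\quad J_1=\nxt J_0,\quad\dots,\quad J_k=\val H.
\]
Its calls are distinct, since the run terminates. The step from $J_i$ to $J_{i+1}$ \emph{belongs to} the $\beta$-call $A$ for which $J_{i+1}$ is $\body A$ or $\arg A$.

Let $\sigma_0$ be the identity. Put $\sigma_{i+1}=\sigma_i$ if $J_i$ is a $\beta$-call, and $\sigma_{i+1}=\sigma_i\circ\theta_{J_i}$ if it is a variable. The definition of $q$ gives
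\begin{equation}\label{eq:chain}
\sigma_i(q_{J_i})=q_H\qquad(0\le i\le k).
\end{equation}

The net $U_0$ has a node $@_A$ of index $\len p_A$ for each application call $A\in\Calls$. It has a node $\lambda_H$ of index $\len q_H$ for each head $H$ whose value is an abstraction.

For each head $H$ and each call $J_i$ of its chain, $U_0$ also has a \emph{segment}, whose wires have name $H$. If $J_i$ is not a variable, the segment is one wire with position $\sigma_i(p_{J_i})$. If $J_i$ is a variable, the segment is a copy of the path to its binder in $[t]$, keeping only the auxiliary ports on that path. Its positions are those of the walk from $\sigma_i(p_{J_i})$ to $\sigma_i(\widehat{p_{J_i}})$.

The two ends of the segment are attached as follows. Each auxiliary port mentioned is a new one.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
$J_i$ & \textbf{start port} & \textbf{triple}\\ \hline
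$R$ & root & \\
$\fun A$ & principal port of $@_A$ & \\
$\arg A$ & argument port of $@_A$ & $(H,\sigma_i,\sigma_i(\xi_A))$\\
$\body A$ & body port of $\lambda_{\fun A}$ & $(H,\sigma_i,\emp)$\\
$\opn K$ & body port of $\lambda_K$ & $(H,\sigma_i,\emp)$\\ \hline\hline
$J_i$ & \textbf{end port} & \textbf{triple}\\ \hline
abstraction & principal port of $\lambda_H$ & \\
application $A$ & result port of $@_A$ & $(H,\sigma_i,\emp)$\\
variable bound to $\arg A$ & variable port of $\lambda_{\fun A}$ & $(H,\sigma_{i+1},\sigma_{i+1}(\xi_A))$\\
variable bound to $z_K$ & variable port of $\lambda_K$ & $(H,\sigma_i\circ\theta,\sigma_i(s))$\\ \hline
\end{tabular}
\end{center}
In the last row, $\theta$ and $s$ satisfy $\widehat{p_{J_i}}=\theta(q_K)s$. They exist by Lemma~\ref{lem:pos}(3), applied to $\opn K$, and Lemma~\ref{lem:var}.

\begin{proposition}\label{prop:net}
$U_0$ is a position net. Its positions have size at most $S=2mD$, and its rank is at most $8m^2D^4$.
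\end{proposition}
\begin{proof}
Condition N1 holds by construction. A call $\fun A$ occurs only at the beginning of its own chain, so the principal wire of $@_A$ has name $\fun A$ and position $p_A$. By \eqref{eq:chain}, the principal wire of $\lambda_H$ has name $H$ and position $\sigma_k(p_{J_k})=\sigma_k(q_{J_k})=q_H$. Condition N2 can now be read off the table, using the definition of $p$ for the start ports and \eqref{eq:theta} for variables bound to arguments.

The nodes $@_A$ and $\lambda_H$ have the same name on their principal wires exactly when $A$ is a $\beta$-call and $H=\fun A$. In this case $\body A$ and $\arg A$ are not heads. In a chain, $\body A$ is always preceded by $A$, and $\arg A$ by a variable bound to it. Moreover $H$ is not outer, so neither $\opn H$ nor $z_H$ occurs. The auxiliary ports of the two nodes therefore come in pairs: for each step $J_i,J_{i+1}$ of a chain that belongs to $A$, the end port of segment $i$ and the start port of segment $i+1$. The table shows that paired ports have matching sorts and equal triples. This proves N3.

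By \eqref{eq:size}, Lemma~\ref{lem:pos}(2) and \eqref{eq:chain},
\[
\sz{\sigma_i(p_{J_i})}\le\sz{p_{J_i}}+\sz{\sigma_i(q_{J_i})}=\sz{p_{J_i}}+\sz{q_H}.
\]
A segment adds at most $m$ constructors, so Proposition~\ref{prop:small} bounds all positions by $2mD$.

There are at most $D^2$ segments. They contain at most $mD^2$ control nodes and use at most $2D^2$ auxiliary ports of logical nodes. There are at most $2D$ logical nodes, and the positions on their principal wires have size at most $mD$. So the rank is at most
\[
mD^2\cdot 2mD+2D+2D^2\cdot 2mD\cdot mD\le 8m^2D^4.\qedhere
\]
\end{proof}

\section{Consequences of normalization}\label{sec:cons}

\subsection{From nets to sharing graphs}

\begin{definition}[Morphism]
A \emph{morphism} $h$ from a position net $U$ to a sharing graph $G$ maps nodes to nodes of the same kind and index. Here $\cl$- and $\crr$-nodes count as fans, $\cb$-nodes as brackets and $\cc$-nodes as croissants. It maps the root to the root, and each port of a node to the port of the same name or sort of its image. Ports joined by a wire must go to ports joined by a wire.
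\end{definition}

A morphism need be neither injective nor surjective. There is one from $U_0$ to $[t]$. It sends $@_A$ and $\lambda_H$ to the nodes of the subterms of $A$ and $\val H$, and each control node to the node of which it is a copy.

\begin{lemma}[simulation]\label{lem:sim}
Let $h:U\to G$ be a morphism, and let $v,w$ be the image of an active pair of $U$. Then $v,w$ can be contracted, giving a graph $G'$, and $U$ reduces in at least one step to a net with a morphism to $G'$.
\end{lemma}
\begin{proof}
The pair in $U$ can be contracted by Theorem~\ref{thm:norm}. Since $h$ preserves kinds and indices, the same rule applies to $v,w$. Only principal ports are mapped to principal ports, so the preimages of $v$ and $w$ split into disjoint active pairs. Let $U'$ result from contracting them all. On the untouched nodes we keep $h$.

Suppose that the rule is a commutation. A new node of $U'$ takes the place of an auxiliary port $e$. Map it to the new node of $G'$ that takes the place of $h(e)$. Old wires are then preserved. A new wire of $U'$ is determined by an auxiliary port $e$ of one contracted node and an auxiliary port $e'$ of the other. It goes to the new wire of $G'$ determined by $h(e)$ and $h(e')$.

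Suppose that the rule is an annihilation. A wire of $U'$ comes from a path between two surviving ports, in which old wires alternate with links between corresponding ports of removed nodes. The map $h$ preserves corresponding ports, and a port survives exactly when its image does. So the image is a path of the same form in $G$, which yields a wire of $G'$.
\end{proof}

\subsection{The visit stays inside the net}
We still have to show that Lemma~\ref{lem:sim} applies to every pair selected by the lazy strategy. Fix a reduct $U$ of $U_0$. A $\beta$-call $A$ is \emph{fired} if $@_A$ and $\lambda_{\fun A}$ have been annihilated. Cutting a chain at the steps that belong to unfired calls divides it into \emph{blocks}. A \emph{line} is a path that passes only through control nodes, and whose ends are ports of logical nodes or the root.

\begin{lemma}\label{lem:lines}
If $A$ is fired, the chain of $\fun A$ is a single block. For every other head, and each block $J_i,\dots,J_j$ of its chain, $U$ has a line from the start port of segment $i$ to the end port of segment $j$.
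\end{lemma}
\begin{proof}
By induction on the reduction. In $U_0$ the blocks are single calls and the lines are the segments. A contraction of two control nodes preserves the ends of lines. So does a commutation with a logical node, which removes one control node next to its principal port and inserts one next to each auxiliary port.

When $A$ fires, one wire joins the principal ports of $@_A$ and $\lambda_{\fun A}$. This wire is the line of the first block of $\fun A$, so that block is the whole chain. The annihilation joins the other lines exactly at the steps that belong to $A$.
\end{proof}

A call is \emph{settled} if, for each binding $\arg A$ in its environment, $A$ is fired and $\arg A$ is settled. This is a recursion on environments, and the property depends only on the environment. The call $R$ is settled.

\begin{lemma}\label{lem:settled}
If $H$ is a settled head, all calls in the first block of its chain are settled. This block ends at $\val H$ or at an unfired $\beta$-call.
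\end{lemma}
\begin{proof}
We show that if $J$ is settled and its step belongs to a fired call, then $\nxt J$ is settled. The proof is by induction on the length of the computation of $\val J$. For a variable this is the definition. Let $J$ be a fired $\beta$-call. Then $\fun J$ is settled, and its chain is a single block by Lemma~\ref{lem:lines}. The induction hypothesis, applied along that chain, shows that $\val(\fun J)$ is settled. The environment of $\body J$ adds only the binding $\arg J$, which has the environment of $J$. So $\body J$ is settled.

For the last assertion, the step from a settled variable always belongs to a fired call.
\end{proof}

\begin{proposition}\label{prop:visit}
Let $h:U\to G$ be a morphism. The visit of $G$ from the root either selects the image of an active pair of $U$, or returns. If it returns in weak mode, the root is joined to the principal port of a $\lambda$. If it returns in full mode, it has traced the syntax tree of $u$.
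\end{proposition}
\begin{proof}
Say that a visit \emph{starts at the head $H$} if it leaves the image of the first start port of $H$, carrying an instance of the position on the wire at that port of $U$. By N1 and Lemma~\ref{lem:unfold}, such a visit follows the image of the line of the first block of $H$, and carries instances of the positions on that line. In particular it takes the same branch as the line at every fan. So it either selects the image of an active pair of the line, or reaches the image of its end. Below, ``selects'' always refers to the image of an active pair of $U$.

We use the following observation. A path through control nodes of $U$ from a principal port to a principal port contains an active pair. Otherwise each node on it would be entered by its auxiliary port and left by its principal port, and the last wire would join two principal ports.

\smallskip\noindent
\textbf{Claim 1.} \emph{If $A$ is a settled, unfired $\beta$-call, a visit starting at $\fun A$ selects.}

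Use induction on the length of the computation of $\val A$. If the first block of $\fun A$ is the whole chain, its line joins the principal ports of $@_A$ and $\lambda_{\fun A}$, and the observation applies. Otherwise, by Lemma~\ref{lem:settled}, the block ends at a settled, unfired $\beta$-call $A'$ with a shorter computation. Unless it has already selected, the visit enters $h(@_{A'})$ by the result port. By N2 its position is an instance of the one on the principal wire of $@_{A'}$. It therefore continues with a visit starting at $\fun A'$, which selects by induction.

\smallskip\noindent
\textbf{Claim 2.} \emph{In full mode, a visit starting at a settled outer head $H$ selects, or returns having traced the syntax tree of $\nf H$.}

Use induction on $|\nf H|$. Assume that the visit reaches the end of the first line. If the first block ends at an unfired $\beta$-call, Claim 1 applies as above. Otherwise it ends at $V=\val H$, which is settled.
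\begin{itemize}
\item If $V$ is a variable, the visit enters a variable port and returns.
\item If $V$ is an abstraction, the visit enters $h(\lambda_H)$ by the principal port. The start port of $\opn H$ is a body port of $\lambda_H$ with the identity substitution. So the visit continues at the settled outer head $\opn H$.
\item If $V$ is neutral, the visit enters $h(@_V)$ by the result port. It carries an instance $\tau(\alpha)$ of the position $\alpha$ on the principal wire of $@_V$, so its first recursive visit starts at $\fun V$. The second carries $\tau(\alpha)\xi$, while the wire at the start port of $\arg V$ has position $\alpha\xi_V$. Now $\alpha$ arises from $p_V$ by unfoldings and does not contain $\xi_V$. Hence $\tau(\alpha)\xi$ is an instance of $\alpha\xi_V$, and the second visit starts at $\arg V$. Both heads are outer and settled.
\end{itemize}
The induction hypothesis completes the last two cases.

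\smallskip
The root wire of $U$ has position $\emp$, since contractions keep the labels of old wires. So the visit from the root starts at $R$, and Claim 2 settles the full mode.

In weak mode, Lemma~\ref{lem:settled} and Claim 1 show that the visit selects, unless it follows a line from the root to the principal port of $\lambda_R$ with no active pair on it. Suppose that this line contained a control node. The first one would be entered by its auxiliary port, since no unfolding is defined on $\emp$. The observation would then give an active pair. So the line is a single wire.
\end{proof}

\subsection{The cost of optimal reduction}

\begin{theorem}[polynomial overhead]\label{thm:main}
Let $t$ be a closed $\lambda$-term of size $m$.
\begin{enumerate}
\item Suppose that call-by-need, call-by-name or call-by-value evaluates $t$ in $n$ $\beta$-steps. Then weak lazy reduction of $[t]$ ends, with an abstraction at the root, after at most
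\[
8m^2(3n+1)^4
\]
interactions.
\item Suppose that $t$ has normal form $u$. Let $n$ be the number of leftmost steps from $t$ to $u$, or the possibly smaller lazy cost of the full run. Then full lazy reduction of $[t]$ ends, in a graph whose visit traces $u$, after at most
\[
8m^2(3n+|u|)^4
\]
interactions.
\end{enumerate}
All interactions are counted, including those of brackets and croissants.
\end{theorem}
\begin{proof}
There is a morphism from $U_0$ to $[t]$. Suppose that the current graph receives a morphism from a reduct $U$ of $U_0$. By Proposition~\ref{prop:visit}, either the reduction ends as stated, or the visit selects the image of an active pair of $U$. In the second case Lemma~\ref{lem:sim} shows that the interaction is possible, and that the next graph receives a morphism from a net obtained from $U$ by at least one contraction.

By Theorem~\ref{thm:norm} and Proposition~\ref{prop:net}, this happens at most $8m^2D^4$ times. Lemma~\ref{lem:count} and Remark~\ref{rem:cost} give the two bounds.
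\end{proof}

\begin{corollary}
On a Turing machine, weak lazy reduction runs in time polynomial in $m$ and $n$, and full lazy reduction in time polynomial in $m$, $n$ and $|u|$. This includes the search for active pairs.
\end{corollary}
\begin{proof}
The graph $[t]$ has $O(m^2)$ nodes. An interaction adds at most two nodes and raises the largest index by at most one, so all graphs have polynomial size. By the proof of Proposition~\ref{prop:visit}, a visit follows at most $D+1$ lines in weak mode and $D+|u|$ lines in full mode. The number of nodes on a line is at most the rank. Each move of the visit adds at most one symbol to the carried position.
\end{proof}

Open terms are covered by part 2 of the theorem, after abstracting their free variables.

\section{Discussions and future work}

\subsection{Contexts and unshared graphs: a comparison}
Several ingredients of the proof come from earlier work. Entries and the action of control nodes on them are the contexts of~\cite{Lamping,GAL}. Their connection with call-by-name environment machines is due to Danos and Regnier~\cite{DR99}, and was developed by Accattoli, Dal Lago and Vanoni~\cite{ADV21}. The chain from an application to its abstraction is a form of the paths of Asperti and Laneve~\cite{AL95}.

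Comparing a sharing graph with a graph of unary control nodes, through a morphism, is the method of Guerrini, Martini and Masini~\cite{GMM03}. It is also the basis of~\cite{GS17}. Giving a logical node one port for each use is familiar from polyadic approximations~\cite{MPV18}. The ordering in Proposition~\ref{prop:small}, which charges a needed argument before the body, is the clairvoyant view of laziness of Hackett and Hutton~\cite{HH19}.

From~\cite{MMZ} we take the treatment of a level as a token that is bound and later instantiated. With closed contexts alone, an argument needs a separate annotation for each use, and the net has the size of a call-by-name run. With the token $\xi_A$ it is annotated once, and its uses differ only in the substitutions of N2. The size bound of Proposition~\ref{prop:small} and the rank argument of Theorem~\ref{thm:norm} are, to our knowledge, new.

Within its typed fragments, the bound of~\cite{GS17} has a smaller degree than ours and is measured against proof-net reduction. Theorem~\ref{thm:main} needs no typing and counts the bookkeeping.

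\subsection{Future Work}
We do not claim that the exponent $4$ is the best possible. The term $|u|$ appears in the second bound because the strategy visits the whole normal form. A strategy that leaves the result shared, in the manner of~\cite{ADL16}, might avoid it.

Theorem~\ref{thm:main} compares the optimal algorithm with ordinary evaluators. It does not decide whether bookkeeping can be organized so as to cost only a polynomial in the number of $\beta$- and fan interactions. By~\cite{LM96} this fails for the rules used here. The question concerns variants that merge control nodes, such as the safe operators of Asperti and Chroboczek~\cite{AC97}, and treating it with positions would require a compressed representation of entries.

\end{document}
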